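\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\setlist[enumerate]{label=(\roman*),leftmargin=0.9cm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
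\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}
\newcommand{\Db}{D^b}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\Id}{Id}

\title{A Hitchin--Kobayashi correspondence for Bridgeland stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hitchin--Kobayashi correspondence for Bridgeland stability on smooth projective varieties of every dimension. For the large volume stability conditions constructed by Li, we build a Nahm transform which takes all objects of the heart of bounded mass to vector bundles on a curve. A framed object is stable exactly when the vortex equations on its transform can be solved, and this characterises both stable and semistable objects. The transform preserves Harder--Narasimhan slopes up to an arbitrarily small error, and the Bridgeland mass is a limit of infima of a curvature functional. The main ingredient is a vanishing theorem showing that Bridgeland hearts are detected by the cohomology of twists by vector bundles.
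\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Narasimhan--Seshadri, Donaldson and Uhlenbeck--Yau, the slope stability of a vector bundle can be detected by solving a differential equation. The same has long been expected of Bridgeland stability \cite{Bri}. McCarthy's thesis records this expectation in the following form.

\begin{conjecture}[Folklore, see {\cite[Conj.~1.2]{McC}}]\label{conj}
A Calabi--Yau threefold $X$ carries a stability condition with central charge $-\int_X e^{-B-i\omega}\ch(E)\sqrt{\Td(X)}$, together with a differential equation for some kind of Hermitian structure on the objects of its heart, such that an object is stable exactly when the equation has a solution.
\end{conjecture}

The two halves of the conjecture have fared differently.
\begin{itemize}
\item The stability conditions now exist. Building on work of Liu \cite{Liu}, Li constructed large volume stability conditions on every smooth projective variety \cite{Li}, and these have proper moduli spaces \cite{LLL}. The precise central charge above is treated in \cite{OAI}.
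\item The usual candidate for the equation is the deformed Hermitian Yang--Mills equation, or more generally the $Z$-critical equation. It corresponds to an asymptotic stability condition for bundles with locally free graded object \cite{DMS,McC}. Non-perturbative results in higher rank are known on surfaces, see \cite{KS} and, under symmetry assumptions, \cite{CZ,LS}. However, this equation is only defined for vector bundles, and a Bridgeland stable line bundle need not admit a solution \cite{CS}.
\item For general complexes, a metric criterion is available when the problem reduces to quiver representations \cite{King}, or when a Fourier--Mukai equivalence reduces it to sheaves, as on abelian and K3 surfaces \cite{MYY}. A conjectural general framework is proposed in \cite{HKKP}.
\end{itemize}

In this paper we prove a version of the second half of the conjecture in every dimension. The conjecture leaves the notion of Hermitian structure open, and we take it to be a metric on a transform of the object.

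Let $X\subset\PP^n$ be a smooth complex projective variety with normal bundle $N_X$, and let $\sigma=(Z,\cP)$ be one of Li's stability conditions, recalled in Section~\ref{sec:Li}. Its central charge is
\begin{equation}\label{eq:charge}
Z(E)=-\int_X e^{-B-i\omega}\ch(E)\Td(N_X)^{-1},
\end{equation}
where $B$ and $\omega$ are rational multiples of the hyperplane class and $\omega$ is large. We write $\cA=\cP(0,1]$ for the heart. The \emph{mass} $m(E)$ is the sum of $|Z|$ over the Harder--Narasimhan factors of $E$, and $\cA_R$ is the set of objects of $\cA$ of mass at most $R$.

A \emph{Nahm transform} is a functor
\[
\Psi:\Db(X)\to\Db(\Sigma),\qquad \Psi(E)=p_{\Sigma*}(p_X^*E\otimes\cK),
\]
where $(\Sigma,\omega_\Sigma)$ is a compact Riemann surface with a K\"ahler form and $\cK$ is a vector bundle on $X\times\Sigma$. All functors are derived. For a bundle on $\Sigma$ with Hermitian metric $h$ we put $K(h)=\frac{i}{2\pi}\Lambda F(h)$, and we normalise slopes by $\mu=\deg/(\rk\cdot\vol\Sigma)$.

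Fix $G\in\cA$. Following Joyce--Song \cite{JS}, we call a non-zero object $E\in\cA$ with a morphism $s:G\to E$ a \emph{stable framed object} if $E$ is semistable, of phase $\phi$ say, and $s$ does not factor through a proper subobject of $E$ in $\cP(\phi)$. The zero subobject is included here. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $R>0$ and $G\in\cA$. There are a Nahm transform $\Psi$ and a number $\delta>0$ such that $\Psi(G)$ and all $\Psi(E)$ with $E\in\cA_R$ are vector bundles, and the following holds. Fix any Hermitian metric on $\Psi(G)$. For $0\ne E\in\cA_R$ and $s:G\to E$, the vortex equations
\begin{equation}\label{eq:vortex}
\begin{aligned}
K(h)+e^{-u}\,\Psi(s)\Psi(s)^*&=\big(\mu(\Psi(E))+\delta\big)\Id,\\
K(e^u)-e^{-u}\,|\Psi(s)|^2&=-\delta\rk\Psi(E),
\end{aligned}
\end{equation}
for Hermitian metrics $h$ on $\Psi(E)$ and $e^u$ on $\cO_\Sigma$, have a solution if and only if $(E,s)$ is a stable framed object. The solution is unique up to a common rescaling of $h$ and $e^u$.
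\end{theorem}

\begin{corollary}\label{cor:main}
Given $R$, the object $G$ can be chosen so that for every non-zero $E\in\cA_R$:
\begin{enumerate}
\item $E$ is Bridgeland semistable if and only if \eqref{eq:vortex} is solvable for some $s$;
\item $E$ is Bridgeland stable if and only if \eqref{eq:vortex} is solvable for every $s\neq0$.
\end{enumerate}
\end{corollary}

The stability condition is fixed here, so no large volume limit is taken. The object $E$ may be a complex, and nothing is assumed about its rank or singularities.

Behind the correspondence is a comparison of Bridgeland stability with slope stability on curves. We call a phase $\theta$ \emph{rational} if $e^{i\pi\theta}$ is a positive multiple of an element of $\QQ(i)$. We write $Z_\theta=e^{-i\pi\theta}Z$ and $\nu=-\Re Z_\theta/\Im Z_\theta$.

\begin{theorem}\label{thm:transform}
Let $R,\varepsilon>0$, and let $\theta\in(0,1)$ be a rational phase smaller than the phases of all semistable objects of $\cA_R$. There are a Nahm transform $\Psi$ and $c>0$ such that
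\begin{equation}\label{eq:numerics}
\rk\Psi(E)=c\Im Z_\theta(E),\qquad \deg\Psi(E)=-c\vol(\Sigma)\Re Z_\theta(E)
\end{equation}
for all $E$, and $\Psi(E)$ is a vector bundle for all $E\in\cA_R$. If $E\in\cA_R$ is semistable, every Harder--Narasimhan slope of $\Psi(E)$ is within $\varepsilon$ of $\nu(E)$.
\end{theorem}

This gives an Atiyah--Bott formula for the mass.

\begin{corollary}\label{cor:mass}
In the setting of Theorem~\ref{thm:transform}, every $E\in\cA_R$ satisfies
\[
m(E)\ \le\ \inf_h\ \frac1{c\vol(\Sigma)}\int_\Sigma\tr\sqrt{\Id+K(h)^2}\ \omega_\Sigma\ \le\ (1+\varepsilon)\,m(E),
\]
where $h$ runs over the Hermitian metrics on $\Psi(E)$.
\end{corollary}

The main ingredient is an analogue of Serre vanishing for Bridgeland hearts.

\begin{theorem}\label{thm:vanishingX}
Let $\theta\in(0,1)$ be a rational phase and $\cS\subset\Db(X)$ a bounded set. There is a vector bundle $V$ on $X$, with $\chi(V\otimes-)$ a positive multiple of $\Im Z_\theta$, such that for $E\in\cS$,
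\[
E\in\cP(>\theta)\ \Rightarrow\ H^{>0}(X,V\otimes E)=0,\qquad E\in\cP(<\theta)\ \Rightarrow\ H^{\le0}(X,V\otimes E)=0.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} falls short of a literal reading of Conjecture~\ref{conj} in three ways. The equation lives on an auxiliary curve, which depends on the bound $R$. It involves a framing, and we do not prove that the transform of a polystable object is Hermite--Einstein. Finally, \eqref{eq:charge} is a polynomial central charge in the sense of \cite{DMS}, but it has $\Td(N_X)^{-1}$ in place of $\sqrt{\Td(X)}$.
\end{remark}

Let us describe the proof. Li's stability conditions are induced from a power $A$ of an elliptic curve, where they are invariant under $A\times\hat A$. A curve in $A\times\hat A$ therefore turns an object into a family of objects over that curve. For a suitable curve, the rank and degree of this family are the two components of the central charge. We treat the family as a vector bundle with coefficients in the heart, and prove versions of two classical results for it: the Grauert--M\"ulich theorem \cite[\S3.1]{HL}, and Faltings' cohomological criterion for semistability \cite{Fal}. The same argument, applied to a different heart, lowers the dimension of $A$ by one. This gives Theorem~\ref{thm:vanishingX} by induction.

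The induction runs parallel to Liu's construction of stability conditions on products \cite{Liu}. The use of matrices of evaluation maps is in the spirit of \cite{AK}. A description of Bridgeland stability on abelian surfaces by ranks of cohomology groups was given by Lahoz--Rojas \cite{LR}.

Section~\ref{sec:prelim} collects the results that we quote, and Section~\ref{sec:matrices} contains some linear algebra. The argument on curves is in Section~\ref{sec:convolution}. We prove the vanishing theorem in Section~\ref{sec:vanishing} and the correspondence in Section~\ref{sec:correspondence}.

\section{Preliminaries}\label{sec:prelim}

Varieties are smooth, complex and projective unless stated otherwise. For the heart $\cB$ of a bounded $t$-structure we write $\cD_\cB^{\le0}$, $\cD^{\ge0}_\cB$ and $H^j_\cB$ for the aisles and the cohomology objects. A set of objects of $\Db(Y)$ is \emph{bounded} if its members all occur as fibres of one perfect complex on $Y\times T$, with $T$ a scheme of finite type.

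All our central charges take values in a lattice in $\QQ(i)$. Consequently the heart $\cP(\theta,\theta+1]$ is Noetherian for every rational phase $\theta$ \cite[Prop.~5.0.1]{AP}. The rational phases form a dense subgroup of $\RR$.

\subsection{Li's stability conditions}\label{sec:Li}

Let $C$ be an elliptic curve and $A=C^n$. Let $\Theta$ be the sum of one fibre of each projection $A\to C$, and let $\pi:A\to(\PP^1)^n\to\PP^n$ be the quotient by signs and permutations. Write $\iota:X\to\PP^n$ for the inclusion.

\begin{theorem}[\cite{Liu}, {\cite[\S\S5--6]{Li}}, \cite{LLL}]\label{thm:Li}
For rational $a>0$ and $b$ there is a stability condition on $\Db(A)$, with slicing $\cP^{a,b}$ and central charge $-\int_Ae^{-(b+ia)\Theta}\ch$, which has the following properties.
\begin{enumerate}
\item The slicing is invariant under translations and under twisting by $\hat A=\operatorname{Pic}^0(A)$. Skyscraper sheaves are stable of phase $1$.
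\item For a positive integer $j$, the conditions $F\in\cP^{a,b}(\phi)$, $[j]^*F\in\cP^{j^2a,j^2b}(\phi)$ and $F(\Theta)\in\cP^{a,b+1}(\phi)$ are equivalent.
\item For $a$ large, $\cP(\phi)=\{E:\pi^*\iota_*E\in\cP^{a,b}(\phi)\}$ is the slicing of a stability condition $\sigma$ on $\Db(X)$ with the support property. Its semistable objects of any given class and phase form a bounded set.
\end{enumerate}
\end{theorem}

Since $\pi^*\cO(1)\equiv2\Theta$, the central charge of $\sigma$ is a positive multiple of \eqref{eq:charge}, and we rescale it to be equal to \eqref{eq:charge}. By the support property and (iii), the set $\cA_R$ is bounded, and $Z$ takes finitely many values on it.

\begin{definition}
A stability condition on $\Db(C^n)$ is \emph{standard} if its central charge is $\xi\int e^{-ia\Theta}\ch$ for some $\xi\in\QQ(i)$ and $a\in\QQ_{>0}$, its slicing is invariant under $A\times\hat A$, and skyscraper sheaves are semistable with phase in $(0,1)$.
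\end{definition}

Using (ii) we can make $b$ an integer and then twist it to zero. We then rotate the phases by a rational $\theta\in(0,1)$. This gives a finite surjection $\varpi:A\to\PP^n$, a line bundle $\cM$ on $A$, and a standard stability condition $(Z_A,\cP_A)$ such that the functor
\begin{equation}\label{eq:Pi}
\Pi(E)=\cM\otimes\varpi^*\iota_*E
\end{equation}
maps $\cP(\phi)$ into $\cP_A(\phi-\theta)$, and $Z_A\circ\Pi$ is a positive multiple of $Z_\theta$.

\subsection{Families of $t$-structures}

For $\cF\in\Db(Y\times T)$ and $t\in T$ we write $\cF_t$ for the derived fibre. We denote the projection to $Y$ by $p$ and the inclusion of a fibre by $i_t$.

\begin{theorem}[{\cite[\S\S2--3]{AP}, \cite[\S3.3]{Pol}}]\label{thm:AP}
Let $\cB\subset\Db(Y)$ be a Noetherian heart, and let $\cO(1)$ be ample on $T$.
\begin{enumerate}
\item The objects $\cF$ with $p_*\cF(j)\in\cB$ for $j\gg0$ form a Noetherian heart $\cB_T\subset\Db(Y\times T)$. This $t$-structure is local on $T$. The functors $i_{t*}$ and tensor product with vector bundles from $T$ are $t$-exact.
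\item Every object of $\cB_T$ is a quotient of some $P\boxtimes\cO(-j)$ with $P\in\cB$.
\item We have $\cF_t\in\cD^{\le0}_\cB$ if and only if $\cF$ lies in $\cD_{\cB_T}^{\le0}$ over a neighbourhood of $t$. If $\cF_t\in\cB$, then $\cF$ lies in the heart over a neighbourhood of $t$.
\item If $T$ is a curve and $\cF\in\cB_T$, then $\cF_t\in\cB$ for all but finitely many $t$.
\end{enumerate}
\end{theorem}

Suppose that $T=\Sigma$ is a curve and $\cF\in\cB_\Sigma$. The triangle $\cF\to\cF(t)\to i_{t*}\cF_t$ shows that $\cF_t\in\cD_\cB^{[-1,0]}$, and that
\begin{equation}\label{eq:torsion}
\ker\big(\cF\to\cF(t)\big)=i_{t*}H^{-1}_\cB(\cF_t).
\end{equation}
We call $\cF$ \emph{flat} if all its fibres lie in $\cB$. By \eqref{eq:torsion}, subobjects of flat objects are flat. Comparing $\cF$ with its twist by a large general divisor gives
\begin{equation}\label{eq:amplitude}
p_*\cF\in\cD_\cB^{[0,1]}.
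\end{equation}
Thus $R^0\cF:=H^0_\cB(p_*\cF)$ is left exact in $\cF$, and $R^1\cF:=H^1_\cB(p_*\cF)$ is right exact.

The next lemma reduces statements about bounded sets to statements about finite sets.

\begin{lemma}\label{lem:finite}
Let $(Z,\cP)$ be one of our stability conditions on $Y$. Let $\theta$ be a rational phase, $l$ a positive integer, and $\cS$ a bounded set.
\begin{enumerate}
\item If $\cS\subset\cP(>\theta)$, there is a finite set $\cG\subset\cP(>\theta)$ such that $\cS$ lies in the extension closure of $\cG$ and $\cP(>\theta+l)$.
\item If $\cS\subset\cP(<\theta)$, there is a finite set $\cG\subset\cP(<\theta)$ such that $\cS$ lies in the extension closure of $\cG$ and $\cP(<\theta-l)$.
\item If $\cS\subset\cP(\theta,\theta+1]$, one object of this heart surjects onto every member of $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\cB=\cP(\theta,\theta+1]$. After stratifying and compactifying the parameter space, we may assume that $\cS$ consists of fibres of $\cF\in\Db(Y\times T)$, with $T$ smooth and projective.

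In (i), replacing $\cF$ by $\tau^{\le0}\cF$ does not change these fibres, by Theorem~\ref{thm:AP}(iii). We apply Theorem~\ref{thm:AP}(ii) repeatedly to the cohomology objects of $\cF$. This writes $\cF$ as an iterated extension of objects of $\cD^{\le-l}_{\cB_T}$ and finitely many objects $P\boxtimes\cO(-j)[e]$, with $P\in\cB$ and $e\ge0$. Taking fibres proves (i).

Part (ii) is (i) for the stability condition obtained by derived duality. For (iii), apply Theorem~\ref{thm:AP}(ii) to $H^0_{\cB_T}(\cF)$ and take fibres.
\end{proof}

\subsection{Vortex equations}

Let $\varsigma:\cN_0\to\cN$ be a morphism of vector bundles on $\Sigma$, where $\cN\ne0$ and $\cN_0$ has a fixed Hermitian metric. Suppose that $\vol\Sigma$ is rational and that $\delta>0$ is irrational. Put $\tau=\mu(\cN)+\delta$.

\begin{theorem}[{\'Alvarez-C\'onsul--Garc\'ia-Prada \cite[Thm.~3.1]{AG}}]\label{thm:vortex}
The equations
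\[
K(h)+e^{-u}\varsigma\varsigma^*=\tau\Id,\qquad K(e^u)-e^{-u}|\varsigma|^2=-\delta\rk\cN
\]
have a solution if and only if
\begin{itemize}
\item[$(\alpha)$] every non-zero subbundle of $\cN$ has slope less than $\tau$, and
\item[$(\beta)$] every non-zero quotient bundle of $\coker\varsigma$ has slope greater than $\tau$.
\end{itemize}
The solution is unique up to a common rescaling of $h$ and $e^u$.
\end{theorem}

This extension of Bradlow's theorem \cite{Bra} is the correspondence of \cite{AG} for the twisted quiver bundle $\cO_\Sigma\otimes\cN_0\to\cN$. Conditions $(\alpha)$ and $(\beta)$ express its stability. Polystability is equivalent to stability here, because no bundle has the irrational slope $\tau$.

\section{General matrices}\label{sec:matrices}

In this section $\cL$ is a $\CC$-linear abelian category with an additive function $f$, which is a positive integer on each non-zero object. We call $f$ the \emph{length}. The morphism spaces of $\cL$ may be infinite-dimensional, so we cannot count parameters. For vector spaces, Proposition~\ref{prop:Hall} below is a weak form of the theory of non-commutative rank \cite{CB,FR}. Our proof uses the concavity of ranks, as in \cite{DM}.

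\begin{lemma}\label{lem:pencil}
Let $\xi,\xi':M\to N$ be morphisms in $\cL$. For all but finitely many $z\in\CC$,
\[
f\big(\im(\xi+z\xi')\big)\ge f\big(\xi M+\xi'(\ker\xi)\big).
\]
\end{lemma}

\begin{proof}
Suppose first that $\xi$ is injective, and put $M_z=\ker(\xi+z\xi')$. On $M_z$ we have $\xi'=-z^{-1}\xi$. For a finite set of non-zero values of $z$, the kernel of $\bigoplus M_z\to M$ is therefore preserved by the diagonal operator with entries $z^{-1}$. It is thus the sum of its components, and these vanish. Hence at most $f(M)$ of the $M_z$ are non-zero.

Now suppose that $M_0=\ker\xi\ne0$. For $z\ne0$, the map $\xi+z\xi'$ sends $M_0$ onto $\xi'M_0$. The claim follows by induction on $f(M)$, applied to the induced maps $M/M_0\to N/\xi'M_0$.
\end{proof}

Call a subset of a finite-dimensional complex vector space \emph{thick} if it is non-empty, and contains all but finitely many points of each affine line that meets it. A thick set spans the space, and a finite intersection of thick sets is thick. Non-empty Zariski open sets are thick. In a linear space of morphisms, those with image of maximal length form a thick set, by Lemma~\ref{lem:pencil}.

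For a finite-dimensional subspace $\cX\subset\Hom(M,N)$ and a subobject $U\subset M$, we write $\cX U$ for the sum of the images of $U$.

\begin{proposition}\label{prop:Hall}
Let $\rho>0$. Consider the $q\times p$ matrices with entries in $\cX$, as morphisms $M^p\to N^q$.
\begin{enumerate}
\item Suppose that $f(\cX U)\ge\rho f(U)$ for all $U\subset M$, and that $q\ge p/\rho+f(N)+1$. Then the injective matrices form a thick set.
\item Suppose that $f(M/U)\ge\rho f(N/\cX U)$ for all $U\subset M$, and that $p\ge q/\rho+f(M)+1$. Then the surjective matrices form a thick set.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (ii) follows from (i) in the opposite category. For (i) it is enough to find one injective matrix.

Let $\cR=\cX^p\subset\Hom(M^p,N)$ be the space of rows. Choose rows $\xi_1,\dots,\xi_q$ so that, for every subset $I$ of the indices, the map $\xi_I:M^p\to N^I$ has image of the maximal possible length. Put $M_I=\ker\xi_I$. If $i\notin I$ and $|I|=j-1$, then $r_j:=f(\xi_iM_I)$ depends only on $j$. It is the maximum of $f(\xi M_I)$ over $\xi\in\cR$. Lemma~\ref{lem:pencil} therefore gives
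\begin{equation}\label{eq:rows}
\cR M_{I\cup\{i\}}\subset\xi_iM_I .
\end{equation}
In particular $r_{j+1}\le r_j$.

Suppose that $r_{j+1}=r_j>0$. Put $J=\{1,\dots,j\}$ and $N'=\cR M_J$. By \eqref{eq:rows}, for each $i\in J$ we have
\[
\xi_{j+1}M_J\subset N'\subset\xi_iM_{J\setminus i}.
\]
The outer terms both have length $r_j$, so all three are equal. The rows $\xi$ with $\xi M_J=N'$ form a thick set. For such a row, $\xi M_{J\setminus i}$ contains $N'$ and has length at most $r_j$, so it equals $N'$. Since a thick set spans, $\cR M_{J\setminus i}=N'$.

Let $U\subset M$ be the largest subobject with $\cX U\subset N'$. We have shown that $M_{J\setminus i}\subset U^p$, and that $\xi_J$ maps $M_{J\setminus i}$ onto the $i$th summand of $(N')^J$. So $\xi_J:U^p\to(N')^J$ is surjective, and
\[
jf(N')\le pf(U)\le pf(N')/\rho .
\]
Hence $j\le p/\rho$.

It follows that for $j>p/\rho$ the integers $r_j\le f(N)$ decrease strictly until they reach zero. Thus $r_q=0$, so $\cR$ kills $M_{\{1,\dots,q-1\}}$. By hypothesis $\cX$ kills no non-zero subobject of $M$, so this kernel vanishes.
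\end{proof}

\section{Convolution along curves}\label{sec:convolution}

Let $A=C^n$, and let $\wp$ be the Poincar\'e bundle on $A\times\hat A$. Let $\eta=(x,\alpha):\Sigma\to A\times\hat A$ be a non-constant map from a connected curve, whose genus we denote by $g\ge1$. Define an autoequivalence of $\Db(A\times\Sigma)$ by
\[
T_\eta\cF=\tau_x^*\cF\otimes(\mathrm{id}\times\alpha)^*\wp,\qquad\text{where }\tau_x(y,t)=(y+x(t),t).
\]
On the fibre over $t$ it acts by the element $\eta(t)$ of $A\times\hat A$. For a vector bundle $W$ on $\Sigma$, the \emph{convolution} of $E\in\Db(A)$ with $W$ is
\[
\Phi_{\eta,W}(E)=p_*\big(T_\eta(E\boxtimes\cO_\Sigma)\otimes W\big)\in\Db(A).
\]

Let $\cB\subset\Db(A)$ be a Noetherian heart which is invariant under $A\times\hat A$. By Theorem~\ref{thm:AP}(iii), both $T_\eta$ and its inverse preserve $\cD^{\le0}_{\cB_\Sigma}$, so $T_\eta$ is $t$-exact. By \eqref{eq:amplitude},
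\begin{equation}\label{eq:amplitude2}
\Phi_{\eta,W}(\cB)\subset\cD^{[0,1]}_\cB .
\end{equation}

The Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{eq:GRR}
\ch\Phi_{\eta,W}(E)=\rk(W)\,D_\eta\ch(E)+\chi(W)\ch(E).
\end{equation}
Here $D_\e ta$ is an endomorphism of $H^*(A,\QQ)$ which depends linearly on $\eta_*[\Sigma]\in H_2(A\times\hat A)$. It is obtained by integrating the Chern character of the universal family over this class. In particular $D_{k\eta}=k^2D_\eta$ for an integer $k$.

Let $C_j$ and $\hat C_j$ be the factors of $A\times\hat A$. The operators attached to their classes act on the $j$th K\"unneth factor of $H^*(A)$. They kill $H^1(C)$, and on a class of rank $r$ and degree $d$ they are
\begin{equation}\label{eq:operators}
[C_j]:(r,d)\mapsto(d,0),\qquad[\hat C_j]:(r,d)\mapsto(0,-r).
\end{equation}
The central charge $\int e^{-ia\Theta}\ch$ is the tensor product of $n$ copies of $\zeta(r,d)=d-iar$. The basic identity, immediate from \eqref{eq:operators}, is
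\begin{equation}\label{eq:rotation}
\zeta\circ\big([C_j]+a^2[\hat C_j]\big)=-ia\,\zeta .
\end{equation}
Every non-zero combination of the classes $[C_j]$ and $[\hat C_j]$ with non-negative rational coefficients has a positive multiple represented by a smooth connected curve. Indeed, take a complete intersection for a suitable product polarisation on the product of the factors that occur.

Now fix $\eta$ and $\lambda\in\QQ$. We evaluate functionals on objects through the Chern character.

\begin{definition}
A \emph{test} consists of an invariant Noetherian heart $\cB\subset\Db(A)$, a linear map $f:H^*(A,\QQ)\to\QQ$ which is non-negative on $\cB$, and an object $E\in\Db(A)$. Put $\ell=f\circ D_\eta-\lambda f$.
\begin{itemize}
\item The test is \emph{negative} if $E\in\cD_\cB^{\ge0}$ and $\ell(E')<0$ for all non-zero $E'\subset H^0_\cB(E)$.
\item The test is \emph{positive} if $E\in\cD_\cB^{\le0}$ and $\ell(E'')\ge0$ for all quotients $E''$ of $H^0_\cB(E)$, with strict inequality when $f(E'')>0$.
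\end{itemize}
\end{definition}

\begin{proposition}\label{prop:key}
Suppose that we are given finitely many tests, each negative or positive. For every sufficiently large integer $k$ there is a vector bundle $W$ on $\Sigma$, with $\deg W/\rk W=g-1-k^2\lambda$, such that $\Phi=\Phi_{k\eta,W}$ has the following properties.
\begin{enumerate}
\item For each negative test, $\Phi(E)\in\cD_\cB^{\ge1}$.
\item For each positive test, $\Phi(E)\in\cD^{\le1}_\cB$ and $f(H^1_\cB\Phi(E))=0$.
\end{enumerate}
\end{proposition}

The proof has three steps. By \eqref{eq:amplitude2} we may assume that $E\in\cB$ in each test. We rescale $f$ so that it takes integer values on objects. Put $r_0=f(E)$, and consider the flat object $\cE=T_{k\eta}(E\boxtimes\cO_\Sigma)$. For $\cF\in\cB_\Sigma$ define
\[
r(\cF)=f(\cF_t),\qquad d(\cF)=f(p_*\cF)+(g-1-k^2\lambda)\,r(\cF).
\]
These functions are additive and take discrete values, and $d(\cF\otimes L)=d(\cF)+r(\cF)\deg L$ for a line bundle $L$ on $\Sigma$. By Theorem~\ref{thm:AP}, we have $r\ge0$, and $r(\cF)=0$ implies $d(\cF)\ge0$. The function $d$ is bounded above on subobjects $\cF\subset\cE$, because $f(p_*\cF)\le f(R^0\cF)\le f(R^0\cE)$. Finally, \eqref{eq:GRR} gives
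\begin{equation}\label{eq:homogeneous}
d\big(T_{k\eta}(E'\boxtimes\cO_\Sigma)\big)=k^2\ell(E').
\end{equation}

\subsection{Step 1: A Grauert--M\"ulich theorem}

For $y\in\RR$, the function $d-yr$ attains its maximum on the subobjects of $\cE$. Let $\cF_y$ be a subobject which is maximal among those attaining it. This exists because $\cB_\Sigma$ is Noetherian.

\begin{lemma}\label{lem:GM}
Every closed interval of length $2gr_0$ contains a number $y$ with the following property. Each fibre $E'$ of $T_{k\eta}^{-1}\cF_y$ is a subobject of $E$ in $\cB$, and satisfies
\[
r(\cF_y)=f(E'),\qquad d(\cF_y)=k^2\ell(E').
\]
\end{lemma}

\begin{proof}
The integer $r(\cF_y)\in[0,r_0]$ is a non-increasing function of $y$. So the interval contains some $y$ with $r(\cF_y)=r(\cF_{y+2g})$. These two subobjects then have the same value of $d$. Hence $\cF=\cF_y$ also maximises $d-(y+2g)r$. Put $\cQ=\cE/\cF$. We obtain:
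\begin{itemize}
\item every quotient of $\cF$ satisfies $d\ge(y+2g)r$;
\item every non-zero subobject of $\cQ$ satisfies $d<yr$.
\end{itemize}
In particular $\cQ$ has no non-zero subobject with $r=0$, so it is flat by \eqref{eq:torsion}. Moreover, a non-zero image $\cI$ of a morphism $\cF\to\cQ\otimes K_\Sigma$ would satisfy
\[
(y+2g)r(\cI)\le d(\cI)<(y+2g-2)r(\cI),
\]
which is impossible. So $\Hom(\cF,\cQ\otimes K_\Sigma)=0$.

Applying $T_{k\eta}^{-1}$ gives an exact sequence of flat objects
\[
0\to\cF'\to\cE'\to\cQ'\to0,\qquad\cE'=E\boxtimes\cO_\Sigma,\qquad\Hom(\cF',\cQ'\otimes K_\Sigma)=0.
\]
Let $J$ be the functor of first jets along $\Sigma$. It is the integral functor whose kernel is the structure sheaf of $\Delta_A\times2\Delta_\Sigma$. There is a natural exact sequence
\begin{equation}\label{eq:jets}
0\to\cF'\otimes K_\Sigma\to J\cF'\to\cF'\to0,
\end{equation}
whose class is the $\Sigma$-component of the Atiyah class of $\cF'$. For $\cE'$ the analogous sequence splits, by a retraction $J\cE'\to\cE'\otimes K_\Sigma$. The composite
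\[
J\cF'\to J\cE'\to\cE'\otimes K_\Sigma\to\cQ'\otimes K_\Sigma
\]
kills $\cF'\otimes K_\Sigma$. It therefore factors through $\cF'$, and so vanishes. Hence the retraction maps $J\cF'$ into $\cF'\otimes K_\Sigma$, and \eqref{eq:jets} splits.

The Chern character is the trace of the exponential of the Atiyah class \cite[\S10.1]{HL}. So $\ch(\cF')$ has no K\"unneth component involving $H^{1,0}(\Sigma)$ or $H^{1,1}(\Sigma)$. Being real, it has none involving $H^{0,1}(\Sigma)$ either. Thus $\ch(\cF')=\ch(E'\boxtimes\cO_\Sigma)$ for any fibre $E'$ of $\cF'$. This fibre is a subobject of $E$ because $\cQ'$ is flat. The lemma now follows from \eqref{eq:homogeneous}.
\end{proof}

\subsection{Step 2: Slope estimates}

The function $\ell$ takes discrete values, and $f\le r_0$ on subobjects and quotients of $E$. So there is $\epsilon>0$, independent of $k$, such that $\ell\le-\epsilon f$ on subobjects of $E$ for a negative test, and $\ell\ge\epsilon f$ on quotients of $E$ for a positive test. Put $b=g(r_0+1)+1$, and take $k$ so large that $k^2\epsilon>b+2gr_0$ for every test.

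For a negative test, choose $y\in[-b-2gr_0,-b]$ as in Lemma~\ref{lem:GM}. Every non-zero $E'\subset E$ has $k^2\ell(E')-yf(E')<0$, whereas the maximum of $d-yr$ is non-negative. So all fibres of $\cF_y$ vanish, and $\cF_y=0$. By the maximality of $\cF_y$,
\begin{equation}\label{eq:negative}
d(\cF)<-b\,r(\cF)\quad\text{for all non-zero }\cF\subset\cE.
\end{equation}
In particular every non-zero $\cF\subset\cE$ has $r(\cF)>0$.

For a positive test, choose $y\in[b,b+2gr_0]$ as in Lemma~\ref{lem:GM}. Since $k^2\ell(E/E')\ge yf(E/E')$, the value of $d-yr$ on $\cE$ is at least its value on $\cF_y$. So $\cE$ attains the maximum, and
\begin{equation}\label{eq:positive}
d(\cQ)\ge b\,r(\cQ)\quad\text{for all quotients }\cQ\text{ of }\cE.
\end{equation}

\subsection{Step 3: The choice of bundle}

By Theorem~\ref{thm:AP}(ii) and the right exactness of $R^1$, we have $R^1(\cE\otimes L)=0$ for all line bundles $L$ of large degree. Choose $L$ of such large degree that, for every test, $M=p_*(\cE\otimes L)$ lies in $\cB$ and the evaluation maps $\ev_t:M\to\cE_t$ are all surjective. We also require that
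\[
e:=\deg L-(g-1-k^2\lambda)>1.
\]
Put $w=f(M)+gr_0+1$. Choose a finite set $\Gamma\subset\Sigma$ with $|\Gamma|>ew$ for every test. Let $N=\bigoplus_{t\in\Gamma}\cE_t$, and let $\cX\subset\Hom(M,N)$ be spanned by the $\ev_t$ with $t\in\Gamma$.

Given $U\subset M$, let $\cF\subset\cE$ be the image of the adjoint map $U\boxtimes L^{-1}\to\cE$, and put $\cQ=\cE/\cF$. We claim that
\begin{equation}\label{eq:estimates}
f(U)\le d(\cF)+(e+g)\,r(\cF),\qquad f(\cX U)\ge|\Gamma|\,r(\cF)-w.
\end{equation}

For the first inequality, take an effective divisor $\Delta$ of degree $g$ with $H^1(\cO(\Delta))=0$. The object $\cF\otimes L(\Delta)$ is a quotient of $U\boxtimes\cO(\Delta)$, so its $R^1$ vanishes. Since $\cF$ is flat,
\[
U\subset R^0(\cF\otimes L)\subset R^0(\cF\otimes L(\Delta))=p_*(\cF\otimes L(\Delta)).
\]
The last object has $f=d(\cF)+(e+g)r(\cF)$, as required. It also follows that $f(p_*(\cF\otimes L))\ge-gr_0$.

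For the second inequality, note that $U\to\cF_t$ is surjective. So $\ev_tU$ is the image of $\cF_t\to\cE_t$, and the kernel of this map is $H_\cB^{-1}(\cQ_t)$. Let $\cF^+\subset\cE$ be the preimage of $\ker(\cQ\to\cQ(\Gamma))$. By \eqref{eq:torsion},
\[
|\Gamma|\,r(\cF)-f(\cX U)=\sum_{t\in\Gamma}f(H_\cB^{-1}\cQ_t)=f(p_*(\cF^+\otimes L))-f(p_*(\cF\otimes L))\le f(M)+gr_0 .
\]
This proves \eqref{eq:estimates}.

We now check the hypotheses of Proposition~\ref{prop:Hall} in the Serre quotient $\cL=\cB/\{f=0\}$.

Consider a negative test and $U\ne0$. Then $\cF\ne0$, so $r(\cF)\ge1$. Since $\cF_t$ is a quotient of $U$, this shows that
\begin{equation}\label{eq:nonull}
f(U)>0\quad\text{for all non-zero }U\subset M.
\end{equation}
By \eqref{eq:negative} and \eqref{eq:estimates}, we have $f(U)\le(e-1)r(\cF)$ and $f(\cX U)\ge(|\Gamma|-w)r(\cF)$. So the hypothesis of Proposition~\ref{prop:Hall}(i) holds with
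\[
\rho=\frac{|\Gamma|-w}{e-1}>\frac{|\Gamma|}{e}.
\]

Consider a positive test. Here $f(M)=d(\cE)+er_0$, so \eqref{eq:positive} and \eqref{eq:estimates} give
\[
f(M/U)\ge(e+b)\,r(\cQ)-gr_0,\qquad f(N/\cX U)\le|\Gamma|\,r(\cQ)+w.
\]
If $r(\cQ)\ge1$, then $f(M/U)\ge(e+1)r(\cQ)$ and $f(N/\cX U)\le(|\Gamma|+w)r(\cQ)$. If $r(\cQ)=0$, then $f(N/\cX U)\le w$. In that case either $f(M/U)\ge1$, or $f(M/U)=0$ and then $f(N/\cX U)=0$ because each $\ev_t$ is surjective. So the hypothesis of Proposition~\ref{prop:Hall}(ii) holds with
\[
\rho=\min\Big\{\frac{e+1}{|\Gamma|+w},\ \frac1w\Big\}>\frac{e}{|\Gamma|}.
\]

Take large integers $p$ and $q$ with $q/p=e/|\Gamma|<1$. A collection of $q\times p$ complex matrices indexed by $\Gamma$ defines both a map $L^p\to\bigoplus_{t\in\Gamma}L_t^q$ and, for each test, a map $M^p\to N^q$. A finite intersection of thick sets is non-empty. So we can choose the matrices such that the first map is surjective, and the second is injective in $\cL$ for each negative test and surjective in $\cL$ for each positive test.

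Let $W$ be the kernel of the first map. Then $\deg W/\rk W=\deg L-e=g-1-k^2\lambda$, and there is an exact triangle
\[
\Phi(E)\to M^p\to N^q .
\]
For a positive test we get $f(H^1_\cB\Phi(E))=0$. For a negative test, $H^0_\cB\Phi(E)$ is a subobject of $M^p$ with $f=0$, so it vanishes by \eqref{eq:nonull}. This proves Proposition~\ref{prop:key}.\qed

\section{The vanishing theorem}\label{sec:vanishing}

Throughout this section $(Z,\cP)$ is a standard stability condition on $A=C^n$. We apply \eqref{eq:amplitude2} to the hearts $\cP(\theta,\theta+1]$, and let the rational phase $\theta$ approach each end of $[\phi-1,\phi)$. This gives
\begin{equation}\label{eq:amplitude3}
\Phi_{\eta,W}(\cP(\phi))\subset\cP[\phi-1,\phi].
\end{equation}

\subsection{Restriction to a fibre}

Write $A=Y\times C$ with $Y=C^{n-1}$. For $F\in\Db(A)$ and $o\in C$, let $F_o\in\Db(Y)$ be the fibre over $o$.

\begin{lemma}\label{lem:restriction}
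The categories $\cP_Y(\phi)=\{F:i_{o*}F\in\cP(\phi)\}$ form a standard stability condition on $Y$, independent of $o$, with central charge $Z_Y=Z\circ i_{o*}$. If $F\in\cP(\phi)$, then $F_o\in\cP_Y[\phi,\phi+1]$.
\end{lemma}

\begin{proof}
The pushforward to $C$ of the Poincar\'e bundle on $C\times\hat C$ is $\cO_0[-1]$ \cite{Muk}. So convolution with the trivial bundle along $\hat C_n$ sends $F$ to $F\otimes\cO_{Y\times0}[-1]$. By \eqref{eq:amplitude3} and translation invariance,
\[
\cP(\phi)\otimes\cO_{Y\times o}\subset\cP[\phi,\phi+1].
\]
The lower bound is the hypothesis of Polishchuk's criterion \cite[Cor.~2.2.2]{Pol} for $\cP_Y$ to be a stability condition. It is clearly standard and independent of $o$. The last claim holds because $i_{o*}$ preserves Harder--Narasimhan filtrations and $i_{o*}F_o=F\otimes\cO_{Y\times o}$.
\end{proof}

For a rational phase $\theta$, let $\cB^\theta\subset\Db(A)$ be the Noetherian heart obtained from $\cP_Y(\theta,\theta+1]$ by Theorem~\ref{thm:AP}, with $T=C$. By part (iii) of that theorem, $\cD^{\le0}_{\cB^\theta}$ consists of the objects whose fibres all lie in $\cP_Y(>\theta)$. In particular $\cB^\theta$ is invariant under $A\times\hat A$.

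\begin{lemma}\label{lem:tilt}
We have $\cP(>\theta)\subset\cD^{\le0}_{\cB^\theta}\subset\cP(>\theta-1)$. Consequently $\cP(\le\theta)\subset\cD^{\ge0}_{\cB^\theta}$ and $\cB^\theta\subset\cP(\theta-1,\theta+1]$.
\end{lemma}

\begin{proof}
The first inclusion follows from Lemma~\ref{lem:restriction}. For the second, let $F\in\cD^{\le0}_{\cB^\theta}$ and $F'\in\cP(\le\theta-1)$. Then $F_o\in\cP_Y(>\theta)$ and $F'_o\in\cP_Y(\le\theta)$ for every $o$. So the pushforward of $F^\vee\otimes F'$ to $C$ has all its fibres in positive degrees. It is then itself concentrated in positive degrees, and $\Hom(F,F')=0$. The remaining claims follow by taking orthogonals.
\end{proof}

\subsection{Induction on the dimension}

\begin{theorem}\label{thm:vanishingA}
Let $n\ge1$ and let $\cS\subset\Db(A)$ be bounded. There is a vector bundle $V$ on $A$, with $\chi(V\otimes-)$ a positive multiple of $\Im Z$, such that for $F\in\cS$,
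\[
F\in\cP(>0)\ \Rightarrow\ H^{>0}(A,V\otimes F)=0,\qquad F\in\cP(<0)\ \Rightarrow\ H^{\le0}(A,V\otimes F)=0.
\]
\end{theorem}

\begin{proof}
Skyscraper sheaves have phase in $(0,1)$. Computing morphisms to and from them shows that objects of $\cP(>n)$ have their cohomology sheaves in degrees $\le-n$, and that objects of $\cP(<-n)$ have theirs in degrees $\ge1$. For such objects the conclusion holds with any $V$. By Lemma~\ref{lem:finite}, and after taking direct sums, it is therefore enough to treat two objects $F^+\in\cP(>0)$ and $F^-\in\cP(<0)$.

Suppose that $n=1$. The semistable objects are then the shifts of slope semistable sheaves \cite[Thm.~9.1]{Bri}, and $\Im Z$ is a positive multiple of $\deg-\mu_0\rk$ for some $\mu_0\in\QQ$. A semistable sheaf has phase in $(-1,1)$, and the sign of its phase is the sign of $\deg-\mu_0\rk$. Any stable bundle $V$ with $\deg V/\rk V=-\mu_0$ has the required properties.

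Now let $n\ge2$. Choose a curve $\eta:\Sigma\to A\times\hat A$ whose class is a positive multiple of
\[
\sum_{j<n}\big([C_j]+a^2[\hat C_j]\big)+(n-1)[C_n].
\]
The functional $Z'(F)=Z_Y(F_o)$ is $Z_Y\otimes r$, where $r$ and $d$ denote rank and degree on the last factor. By \eqref{eq:operators} and \eqref{eq:rotation}, the composite $Z'\circ D_\eta$ is a positive multiple of $Z_Y\otimes(d-iar)$. That is,
\begin{equation}\label{eq:induction}
Z'\circ D_\eta=\kappa Z\quad\text{for some }\kappa>0.
\end{equation}

We take $\lambda=0$. For a rational phase $\theta$, let $f_\theta$ be $\Im(e^{-i\pi\theta}Z')$, rescaled by a positive constant to be rational. It is non-negative on $\cB^\theta$. By \eqref{eq:induction}, the associated functional $\ell$ is a positive multiple of $\Im(e^{-i\pi\theta}Z)$. Choose a rational phase $\theta>0$ with $F^+\in\cP(>\theta)$ and $F^-\in\cP(<-\theta)$.

We claim that $(\cB^\theta,f_\theta,F^+)$ is a positive test. By Lemma~\ref{lem:tilt}, $F^+\in\cD^{\le0}_{\cB^\theta}$. Let $E''$ be a quotient of $H^0_{\cB^\theta}(F^+)$. For $F\in\cP(\le\theta)\subset\cD_{\cB^\theta}^{\ge0}$, the group $\Hom(E'',F)$ injects into $\Hom(F^+,F)=0$. So $E''\in\cP(\theta,\theta+1]$ and $\ell(E'')\ge0$. If equality holds, then $E''\in\cP(\theta+1)$. Its general fibre then lies in both $\cP_Y[\theta+1,\theta+2]$ and $\cP_Y(\theta,\theta+1]$, so $f_\theta(E'')=0$.

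We claim also that $(\cB^{-\theta},f_{-\theta},F^-)$ is a negative test. By Lemma~\ref{lem:tilt}, $F^-\in\cD^{\ge0}_{\cB^{-\theta}}$. Let $E'$ be a non-zero subobject of $H^0_{\cB^{-\theta}}(F^-)$. For $F\in\cP(>-\theta)\subset\cD^{\le0}_{\cB^{-\theta}}$, the group $\Hom(F,E')$ injects into $\Hom(F,F^-)=0$. So $E'\in\cP(-\theta-1,-\theta]$ and $\ell(E')\le0$. Equality would give $E'\in\cP(-\theta)$, which is impossible because the map $E'\to F^-$ is non-zero.

Let $k$, $W$ and $\Phi$ be given by Proposition~\ref{prop:key} for these two tests. By Theorem~\ref{thm:AP}(iv), for general $o\in C$ the cohomology objects of $\Phi(F^\pm)_o$ are the fibres of those of $\Phi(F^\pm)$, with respect to the relevant hearts. An object of $\cP_Y(\theta,\theta+1]$ on which $\Im(e^{-i\pi\theta}Z_Y)$ vanishes lies in $\cP_Y(\theta+1)$. Therefore
\[
\Phi(F^+)_o\in\cP_Y(\ge\theta),\qquad\Phi(F^-)_o\in\cP_Y(\le-\theta).
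\]
Let $V_Y$ be the bundle on $Y$ which the inductive hypothesis provides for these two objects.

Consider the map $\psi:Y\times\Sigma\to A$ given by $\psi(y,t)=(y,o)+kx(t)$. It is finite, since the last component of $x$ is non-constant, and hence it is flat. By base change there is a line bundle $\cM'$ on $Y\times\Sigma$ such that, for every $F$,
\[
H^*(Y,V_Y\otimes\Phi(F)_o)=H^*(A,V\otimes F),\qquad\text{where }V=\psi_*\big(\cM'\otimes(V_Y\boxtimes W)\big).
\]
This $V$ is a vector bundle, and it gives the required vanishing for $F^\pm$. Finally $\chi(W)=0$, so \eqref{eq:GRR} and \eqref{eq:induction} give $Z_Y(\Phi(F)_o)=\rk(W)k^2\kappa Z(F)$. Thus $\chi(V\otimes-)$ is a positive multiple of $\Im Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishingX}]
Apply Theorem~\ref{thm:vanishingA} to $\Pi(\cS)$, where $\Pi$ is the functor \eqref{eq:Pi}. If $V$ is the resulting bundle on $A$, then $\iota^*\varpi_*(\cM\otimes V)$ is the required bundle on $X$.
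\end{proof}

\section{The correspondence}\label{sec:correspondence}

We return to the stability condition $\sigma$ on $X$. Fix a rational phase $\theta\in(0,1)$. For $\vartheta\in(\theta,\theta+1)$ put $\nu(\vartheta)=-\cot\pi(\vartheta-\theta)$, which is the value of $\nu$ on objects of phase $\vartheta$. We write $\cH^0$ for the cohomology sheaf in degree zero.

\subsection{Construction of the transform}

\begin{theorem}\label{thm:general}
Let $\cS\subset\Db(X)$ be bounded, and let $I\subset(\theta,\theta+1)$ be a finite set of rational phases. There is a Nahm transform satisfying \eqref{eq:numerics}, with $\vol\Sigma\in\QQ$, such that the following hold for $E\in\cS$ and $\vartheta\in I$.
\begin{enumerate}
\item If $E\in\cP(\theta,\theta+1)$, then $\Psi(E)$ is a vector bundle.
\item If $E\in\cP(>\vartheta)$, every non-zero quotient bundle of $\cH^0\Psi(E)$ has slope at least $\nu(\vartheta)$.
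\item If $E\in\cP(<\vartheta)$, every non-zero subbundle of $\cH^0\Psi(E)$ has slope at most $\nu(\vartheta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
It is enough to prove the same statement for a standard stability condition on $A$, with $\theta=0$, and then to compose with $\Pi$. Since $\varpi$ is finite and flat, the kernel of the composite is again a vector bundle.

Choose a curve $\eta:\Sigma\to A\times\hat A$ whose class is a positive multiple of $\sum_j([C_j]+a^2[\hat C_j])$. By \eqref{eq:rotation},
\[
Z\circ D_\eta=-i\kappa Z\quad\text{for some }\kappa\in\QQ_{>0}.
\]
Fix $\vartheta\in I$, and put $\lambda=\kappa\nu(\vartheta)\in\QQ$. Then $Z\circ D_\eta-\lambda Z$ is a positive multiple of $e^{-i\pi\vartheta}Z$.

Apply Lemma~\ref{lem:finite} with $l=1$ to $\cS\cap\cP(>\vartheta)$ and to $\cS\cap\cP(<\vartheta)$. Let $F^+$ and $F^-$ be the direct sums of the resulting finite sets. Choose a rational phase $\beta>0$ such that $F^+\in\cP(>\vartheta+\beta)$ and $F^-\in\cP(<\vartheta-\beta)$. We use the two hearts $\cP(\pm\beta,1\pm\beta]$, with $f$ a positive multiple of $\Im(e^{\mp i\pi\beta}Z)$. The corresponding $\ell$ is a positive multiple of $\Im(e^{-i\pi(\vartheta\pm\beta)}Z)$.

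For the upper sign, quotients of $H^0(F^+)$ have their phases in $(\vartheta+\beta,1+\beta]$, so $F^+$ gives a positive test. For the lower sign, subobjects of $H^0(F^-)$ have their phases in $(-\beta,\vartheta-\beta)$, so $F^-$ gives a negative test.

Choose one $k$ which is large enough for every $\vartheta\in I$. Proposition~\ref{prop:key} gives bundles $W_\vartheta$, with
\[
\deg W_\vartheta/\rk W_\vartheta=g-1-k^2\kappa\nu(\vartheta),
\]
such that $\Phi_\vartheta=\Phi_{k\eta,W_\vartheta}$ sends $F^+$ into $\cP(\ge\beta)$ and $F^-$ into $\cP(\le-\beta)$. By \eqref{eq:amplitude3}, it also sends $\cP(>\vartheta+1)$ into $\cP(>0)$ and $\cP(<\vartheta-1)$ into $\cP(<0)$. Hence
\begin{equation}\label{eq:shift}
\Phi_\vartheta\big(\cS\cap\cP(>\vartheta)\big)\subset\cP(>0),\qquad\Phi_\vartheta\big(\cS\cap\cP(<\vartheta)\big)\subset\cP(<0).
\end{equation}

Now apply Theorem~\ref{thm:vanishingA} to the bounded set consisting of the $\Phi_\vartheta(\cS)$, the orbit of $\cS$ under $A\times\hat A$, and the shift of this orbit by $[-1]$. We obtain a bundle $V$ with $\chi(V\otimes-)=c\Im Z$. Define
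\[
\Psi(F)=p_{\Sigma*}\big(V\otimes T_{k\eta}(F\boxtimes\cO_\Sigma)\big),
\]
and give $\Sigma$ a K\"ahler form of volume $k^2\kappa$. The kernel of $\Psi$ is a vector bundle, and for every bundle $W$ on $\Sigma$,
\begin{equation}\label{eq:adjoint}
H^*(\Sigma,\Psi(F)\otimes W)=H^*(A,V\otimes\Phi_{k\eta,W}(F)).
\end{equation}
Taking Euler characteristics and using \eqref{eq:GRR} gives \eqref{eq:numerics}.

The fibre of $\Psi(F)$ at $t$ is $H^*(A,V\otimes F')$, where $F'$ is the image of $F$ under the element $k\eta(t)$ of $A\times\hat A$. If $F\in\cS\cap\cP(0,1)$, this is concentrated in degree zero for every $t$, by the choice of $V$. This proves (i).

On a curve, $\cH^0\Psi(F)$ is a direct summand of $\Psi(F)$. If $F\in\cS\cap\cP(>\vartheta)$, then \eqref{eq:shift} and \eqref{eq:adjoint} give $H^1(\cH^0\Psi(F)\otimes W_\vartheta)=0$. So every quotient bundle $\cN$ of $\cH^0\Psi(F)$ has $\chi(\cN\otimes W_\vartheta)\ge0$, which says that $\mu(\cN)\ge\nu(\vartheta)$. This proves (ii). Part (iii) follows in the same way from the vanishing of $H^0$.
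\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transform}]
The semistable objects of $\cA_R$ have finitely many phases $\phi$, all in $(\theta,1]$. For each of them choose rational phases $\vartheta^-<\phi<\vartheta^+$ in $(\theta,\theta+1)$ with $|\nu(\vartheta^\pm)-\nu(\phi)|<\varepsilon$. Now apply Theorem~\ref{thm:general} to $\cS=\cA_R$.
\end{proof}

We now fix the data in Theorem~\ref{thm:main}. Enlarge $R$ so that $G\in\cA_R$, and choose $\theta$ as in Theorem~\ref{thm:transform}.

Let $(E,s)$ be a stable framed object of phase $\phi$, with $E\in\cA_R$. The cokernel of $s$ in $\cA$ is a quotient of $E$, and it has no non-zero quotient in $\cP(\phi)$. So it lies in $\cP(>\phi)$. Since $(\ker s)[1]\in\cP(>1)$, we have $\Cone(s)\in\cP(>\phi)$. These cones form a bounded set, and $\phi$ is rational. By Lemma~\ref{lem:finite}(i), there is a rational phase $\phi'\in(\phi,\theta+1)$, depending only on $\phi$, such that
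\begin{equation}\label{eq:cone}
\Cone(s)\in\cP(>\phi')
\end{equation}
for all such framed objects.

Since $Z$ takes finitely many values on $\cA_R$, we can choose an irrational $\delta>0$ with the following two properties.
\begin{itemize}
\item $\nu(\phi')>\nu(\phi)+\delta$ for each of the phases $\phi$ above.
\item $\nu(E_1)>\nu(E)+\delta$ whenever $E\in\cA_R$ is unstable with first Harder--Narasimhan factor $E_1$.
\end{itemize}
Let $\Psi$ be given by Theorem~\ref{thm:general} for the following data. The set $\cS$ consists of $\cA_R$ and the cones in \eqref{eq:cone}. The set $I$ consists of the phases $\phi'$, together with the phases $\vartheta^\pm$ from the proof of Theorem~\ref{thm:transform} for some $\varepsilon<\delta$.

By \eqref{eq:numerics} we have $\mu(\Psi(E))=\nu(E)$. By Theorem~\ref{thm:vortex}, it remains to show that $(E,s)$ is stable if and only if $\Psi(s)$ satisfies $(\alpha)$ and $(\beta)$ with $\tau=\nu(E)+\delta$.

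\subsection{Existence implies stability}

Suppose that $E$ is unstable. Both $E_1$ and $E/E_1$ lie in $\cA_R$, so $\Psi(E_1)$ is a subbundle of $\Psi(E)$. Its slope is $\nu(E_1)>\tau$, so $(\alpha)$ fails.

Suppose that $E$ is semistable of phase $\phi$, and that $s$ factors through a proper subobject $E'\in\cP(\phi)$. Both $E'$ and $E/E'$ lie in $\cA_R$, so $\Psi(E/E')$ is a non-zero quotient bundle of $\coker\Psi(s)$. Its slope is $\nu(E)<\tau$, so $(\beta)$ fails.

\subsection{Stability implies existence}

Let $(E,s)$ be stable of phase $\phi$. By Theorem~\ref{thm:general}(iii), subbundles of $\Psi(E)$ have slope at most $\nu(E)+\varepsilon<\tau$. This is $(\alpha)$. We also have $\coker\Psi(s)=\cH^0\Psi(\Cone(s))$. By \eqref{eq:cone} and Theorem~\ref{thm:general}(ii), its quotient bundles have slope at least $\nu(\phi')>\tau$. This is $(\beta)$, and the proof of Theorem~\ref{thm:main} is complete.\qed

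\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Lemma~\ref{lem:finite}(iii), we can choose $G\in\cA$ which surjects onto every member of $\cA_R$. A semistable object with a surjective framing is a stable framed object, which gives (i). A stable object is a stable framed object for every $s\ne0$. If $E$ is strictly semistable, then $G$ surjects onto a proper non-zero subobject of the same phase, and the resulting non-zero framing is not stable. If $E$ is unstable, no framing is stable, and non-zero framings exist. This gives (ii).
\end{proof}

\subsection{The mass formula}

\begin{proof}[Proof of Corollary~\ref{cor:mass}]
We follow Atiyah--Bott \cite{AB}. The Harder--Narasimhan filtration of $E$ is transformed into a filtration of $\Psi(E)$ by subbundles $\cN_j$. The successive quotients have ranks $n_j$ and decreasing slopes $\nu_j$. Put $\gamma(y)=\sqrt{1+y^2}$. By \eqref{eq:numerics}, $c\,m(E)=\sum n_j\gamma(\nu_j)$.

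Given $h$, split the filtration orthogonally, and let $K_j$ be the diagonal blocks of $K(h)$. The convexity of $\gamma$ gives
\[
\tr\gamma(K(h))\ge\sum_jn_j\gamma(\nu_j)+\sum_j\gamma'(\nu_j)(\tr K_j-n_j\nu_j).
\]
By the formula for the curvature of a subbundle, $\int_\Sigma\sum_{i\le j}\tr K_i\,\omega_\Sigma\ge\deg\cN_j$, with equality for the last $j$. The numbers $\gamma'(\nu_j)$ decrease. Summation by parts therefore shows that the last sum above has non-negative integral. This proves the lower bound.

For the upper bound, refine the filtration so that its quotients are stable bundles. By Theorem~\ref{thm:transform}, we can do this so that their slopes are within $\varepsilon$ of the corresponding $\nu_j$. Give each quotient a Hermite--Einstein metric \cite{NS}, and rescale these metrics so that the second fundamental forms tend to zero. The eigenvalues of $K(h)$ then converge uniformly to the slopes of the quotients. The bound follows, since $\gamma(y')\le(1+\varepsilon)\gamma(y)$ when $|y'-y|\le\varepsilon$.
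\end{proof}

\section{Future directions}

The error $\varepsilon$ in Theorem~\ref{thm:transform} originates in Lemma~\ref{lem:GM}. For vector bundles, the analogous error in the Grauert--M\"ulich theorem is removed by the Mehta--Ramanathan theorem. This suggests the following.

\begin{question}
Can $\Psi$ be chosen to send polystable objects of $\cA_R$ to polystable bundles? The framing could then be dropped, and \eqref{eq:vortex} replaced by the Hermite--Einstein equation.
\end{question}

Our argument depends on the symmetries of $C^n$ and on the identity \eqref{eq:rotation}, so it does not apply directly to deformations of $\sigma$.

\begin{question}
Does Theorem~\ref{thm:vanishingX} extend to the connected component of $\sigma$ in the space of stability conditions, and to the stability conditions of \cite{OAI}?
\end{question}

\end{document}
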